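\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\newtheorem*{corollaryA}{Corollary of Theorem A}
\newtheorem*{question}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\Wl}{W^s_{\rm loc}}
\newcommand{\eps}{\epsilon}

\title{A $C^r$ closing lemma for dissipative attractors\\ of surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $C^r$ diffeomorphisms of a closed orientable surface, $2\le r\le\infty$, and their attractors on which area is contracted. Neither hyperbolicity nor a small Jacobian is assumed. Our first main result is a general density theorem: for a $C^r$-generic diffeomorphism, the support of every invariant probability measure on such an attractor lies in the closure of the periodic points. The second is the $C^r$ closing lemma behind it, which holds for mildly dissipative attractors on surfaces of any genus. We also show that mild dissipation is generic on these surfaces. As a byproduct, generically every periodic continuum in an area-contracting attractor contains a periodic point.
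\end{abstract}

\section{Introduction}

Generic surface diffeomorphisms are mostly studied through their periodic orbits, so it is important to know that there are enough of these. In the $C^1$ topology this follows from Pugh's closing lemma \cite{Pu}. For $r\ge2$, the $C^r$ closing lemma is the tenth problem in Smale's list \cite{Sm}. It is known for interval maps \cite{You}, for partially hyperbolic diffeomorphisms with one-dimensional center \cite{GS}, and for area-preserving surface diffeomorphisms \cite{AI,CPZ,EH}. The last results use Floer-theoretic invariants, which are not available when area is not preserved.

In the non-conservative setting, Addas-Zanata and Koropecki \cite{AK}, building on Pixton \cite{Pi}, describe the complement of the closure of a stable manifold for $C^r$-generic maps. They have to assume that a prime ends rotation number is rational. This reflects a general difficulty: it is hard to turn an irrational, non-hyperbolic recurrence into a periodic one by a $C^r$-small perturbation. For hyperbolic measures no perturbation is needed, by Katok's theorem \cite{Ka}. Crovisier and Pujals \cite{CP} proved that none is needed for a class of area-contracting maps of the disk, now called mildly dissipative. On other surfaces one has to perturb, as an attracting circle with irrational rotation number shows. Such circles are the only obstruction under a dominated splitting \cite{PS}, but in general an attractor without periodic points may contain tangencies. To our knowledge, it was not even known that a $C^r$-generic area-contracting map of the annulus has a periodic point.

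The goal of this paper is to close these recurrences in every attractor on which area is contracted.

Let $M$ be a closed connected orientable surface and let $2\le r\le\infty$. A compact set $A$ is an \emph{attractor} of $f\in\diff^r(M)$ if $A=\bigcap_{n\ge0}f^n(S)$ for some compact subsurface $S\ne M$ with $f(S)\subset\inte S$. We do not ask for transitivity. The attractor is \emph{dissipative} if $S$ and a smooth area form can be chosen so that $|\det Df|<1$ on $S$. Examples are the Birkhoff attractors of the annulus and the maximal invariant set of a dissipative H\'enon map in a trapping disk. All measures are probability measures.

\begin{theoremA}
Given $2\le r\le\infty$, let $f$ be a $C^r$-generic element of $\diff^r(M)$. Then the support of every invariant measure on a dissipative attractor of $f$ is contained in the closure of the periodic points.
\end{theoremA}

The same holds for area-expanding repellers, by considering $f^{-1}$.

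Following \cite{CP,CPT}, a dissipative attractor is \emph{mildly dissipative} if, for every ergodic measure on it other than a hyperbolic sink, and for almost every $x$, neither branch of the stable manifold $W^s(x)$ is contained in $S$. Our second main result is the closing lemma itself.

\begin{theoremB}
Let $A$ be a mildly dissipative attractor of $f\in\diff^r(M)$, $2\le r\le\infty$, and let $x$ belong to the support of an invariant measure on $A$. Then $x$ is periodic for diffeomorphisms arbitrarily $C^r$-close to $f$.
\end{theoremB}

To pass from Theorem B to Theorem A we need the following fact. It is the generic form of a question in \cite{CP}, which asks for the same conclusion for all Kupka--Smale maps.

\begin{theoremC}
For $2\le r\le\infty$, all dissipative attractors of a $C^r$-generic element of $\diff^r(M)$ are mildly dissipative.
\end{theoremC}

The proof of Theorem B also shows exactly where a perturbation may be needed.

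\begin{theoremD}
Let $\mu$ be an ergodic measure on a mildly dissipative attractor of a $C^2$ diffeomorphism. Then either the support of $\mu$ is contained in the closure of the periodic points, or it is contained in an attractor without periodic points whose basin is a cycle of open annuli.
\end{theoremD}

This is a two-dimensional version of Blokh's description of graph maps \cite{Bl}. For the disk it is the theorem of \cite{CP} quoted above. That paper also mentions, without stating it, a dichotomy for the annulus due to Crovisier, Kocsard, Koropecki and Pujals, which may overlap with Theorem D.

\begin{corollaryA}
For a $C^r$-generic $f$, $2\le r\le\infty$, every dissipative attractor contains a periodic point, and so does every periodic continuum inside such an attractor.
\end{corollaryA}

This applies, for instance, to the boundary of a periodic open disk, homotopically bounded or not, when that boundary lies in a dissipative attractor. For generic area-preserving maps, by contrast, KAM curves are periodic continua without periodic points.

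Our perturbation is not local. We minimize the sum of the squares of the jumps over all periodic pseudo-orbits of a given rotation type. The jumps of a minimizer form an orbit of the adjoint derivative, similar to the automorphic measures of \cite{DY}. Most of their total length is carried by points with long stable manifolds, and a fixed point argument shows that at nearby such points the jumps have the same direction. A single smooth vector field can therefore reduce the minimum to zero. Pushing along a vector field is also the method of \cite{GS}, where the direction is supplied by a center bundle. We take from \cite{CP} the use of stable manifolds as cross-cuts, and the use of Pliss' lemma to make them uniform.

Our results do not cover recurrent points outside the supports of invariant measures. Nor do they remove the rationality hypothesis in \cite{AK}.

\begin{question}
For a $C^r$-generic diffeomorphism, are the periodic points dense in the nonwandering part of a dissipative attractor? Is the prime ends rotation number of a periodic disk rational whenever its boundary lies in such an attractor?
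\end{question}

Section 2 collects definitions and tools. Section 3 locates the measures that are not approximated by periodic points, and Section 4 contains the perturbation. Section 5 deals with stable arcs of generic maps. The main theorems are deduced in Section 6.

\section{Preliminaries and additional results}

\subsection{Notation and some definitions}

Fix $f$, $S$, an area form and $A$ as above. Every component of $S$ is orientable and has boundary, so there is an immersion $\iota$ of a neighborhood of $S$ into $\R^2$. By Moser's lemma we may take it to be area-preserving. We use a Riemannian metric on $M$ which agrees near $S$ with the flat metric given by $\iota$. Thus tangent vectors to $S$ are vectors of $\R^2$, and $x+v$ is defined for small $v$.

Choose a $C^2$-neighborhood $\mathcal V$ of $f$ and constants $c>0$ and $R\ge\max\{1,c\}$ such that every $g\in\mathcal V$ satisfies
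\[
g(S)\subset\inte S,\qquad |\det Dg|\le e^{-c}\ \text{on }S,\qquad \|Dg^{\pm1}\|\le e^R,
\]
and the second derivatives of $g^{\pm1}$ are uniformly bounded. We write $A(g)=\bigcap_n g^n(S)$; this set has zero area. Throughout,
\[
\eps=\frac{c^2}{10^5R},\qquad \theta=\frac{\eps}{2R+2\eps}.
\]
The letter $C$ denotes constants whose value may change.

An ergodic measure on $A$ has Lyapunov exponents $\lambda^-\le\lambda^+$ with sum at most $-c$. If $\lambda^+<0$, it is a hyperbolic sink. Otherwise almost every point has a one-dimensional stable manifold.

A compact arc $\sigma$ is a \emph{stable arc} if $\operatorname{diam}f^n(\sigma)\to0$. An invariant measure that gives mass to a stable arc has an atom. Hence an invariant measure without periodic components gives no mass to any single stable manifold, and likewise to any unstable manifold.

\begin{lemma}\label{equiv}
For an ergodic measure on $A$ which is not a sink, the following properties, each required at almost every $x$, are equivalent:
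\begin{enumerate}
\item[(i)] no branch of $W^s(x)$ is contained in $S$;
\item[(ii)] no branch of $W^s(x)$ is contained in $A$;
\item[(iii)] no arc of $W^s(x)$ with endpoint $x$ is contained in $A$.
\end{enumerate}
\end{lemma}

{\it Proof:} Both (i) and (iii) imply (ii). If (i) fails, the set of points with a branch in $S$ is forward invariant, so it has full measure. Almost every $x$ then has a branch in $f^n(S)$ for each $n$, and hence a branch in $A$.

If (iii) fails, there are $\delta>0$ and a set of positive measure of points having such an arc, of length $\delta$, in $A$. Almost every orbit visits this set infinitely often. Since compact pieces of the branches are contracted, one of the two branches lies in $A$. $\Box$

\subsection{Stable manifolds of regular points}

Let $G_j$, $j\ge0$, be local diffeomorphisms with the same bounds on derivatives and Jacobian as the maps in $\mathcal V$. Let $z_{j+1}=G_j(z_j)$ be an orbit, with $G_j$ defined on a ball of fixed radius around $z_j$. Put $L_j=DG_j(z_j)$. An \emph{adjoint orbit} is a sequence of nonzero vectors with $\omega_j=L_j^*\omega_{j+1}$. We say that $z_0$ is \emph{$K$-regular} if it has an adjoint orbit such that
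\[
K^{-1}e^{-\eps j}\le|\omega_j|/|\omega_0|\le Ke^{\eps j}\qquad(j\ge0).
\]
For a point of a diffeomorphism we use the constant sequence. If an ergodic measure on $A$ has $\lambda^+=0$, then by Oseledets' theorem almost every point is $K$-regular for some $K$.

\begin{lemma}\label{stable}
There is $\delta>0$ with the following property. Put $\delta_K=\delta K^{-7}$. Through every $K$-regular point $z_0$ passes a $C^1$ arc $\Wl(z_0)$, which is a graph of small slope over the segment of radius $\delta_K$ in $\omega_0^\perp$, is tangent to $\omega_0^\perp$ at $z_0$, and satisfies:
\begin{enumerate}
\item[(a)] $j$ iterations multiply its tangent vectors by at most $CKe^{-cj/2}$;
\item[(b)] it contains every point whose orbit satisfies $|y_j-z_j|\le\delta_Ke^{-cj/2}$ for all $j$;
\item[(c)] it varies continuously in the $C^1$ topology under termwise convergence of the $K$-regular data $(G_j,z_j,\omega_j)$, and it is $C^\infty$ if all the $G_j$ equal one $C^\infty$ map.
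\end{enumerate}
\end{lemma}

{\it Proof:} This is the Lyapunov--Perron method. Writing $y_j=z_j+v_j$, we must solve $v_{j+1}=L_jv_j+r_j$, where $r_j=O(|v_j|^2)$. In the orthonormal frames given by $\omega_j^\perp$ and $\omega_j$, the matrices $L_j$ are triangular. Their product from time $l$ to time $j$ has a diagonal entry of size $|\omega_l|/|\omega_j|$ in the direction of $\omega$. The other diagonal entry has size at most $e^{-c(j-l)}|\omega_j|/|\omega_l|$. Both ratios are at most $K^2e^{2\eps j}$.

Given a source term with $|r_j|\le e^{-cj}$, solve for the $\omega$-component backwards from infinity. Then solve for the other component forwards from a prescribed initial value $s$. The result satisfies $|v_j|\le C(K|s|+K^4)e^{-cj/2}$. So for $|s|\le\delta_K$ the nonlinear problem is a contraction, for the norm $\sup_je^{cj/2}|v_j|$, on a ball whose radius is a small multiple of $K^{-4}$. Its fixed points form $\Wl(z_0)$.

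An orbit as in (b) solves the same equation, because $\langle\omega_j,v_j\rangle\to0$. Items (a) and (c) follow from the implicit function theorem, since the tails of all the series are uniformly small. $\Box$

\medskip
Suppose that the $G_j$ are defined on all of $S$, and let $W^s(z_0)$ be the set of points with $|y_j-z_j|=O(e^{-cj/2})$. The point $z_j$ is $K^2e^{2\eps j}$-regular and $14\eps<c/2$. So, by (b), $W^s(z_0)$ is the union of the preimages of the arcs $\Wl(z_j)$. In particular, every compact arc of $W^s(z_0)$ is a $C^1$ limit of uniformly contracted arcs in the stable manifolds of nearby $K$-regular data. At typical points, $W^s$ is the Pesin stable manifold.

We need two more estimates. Let $z_0$ be $K$-regular for $g\in\mathcal V$, with $|\omega_0|=1$. Let $x,x'\in\Wl(z_0)$ and write $x_j=g^j(x)$. Then
\begin{equation}\label{window}
\|Dg^{j-l}(x_l)\|\le CK^4e^{4\eps j}\qquad(0\le l\le j).
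\end{equation}
For $x=z_0$ this follows from the triangular form. For other $x$ it follows from Gronwall's inequality, since $\|Dg(x_i)-Dg(z_i)\|\le CK\delta_Ke^{-ci/2}$.

Now fix $N$, and for $j\le N$ put $\omega^x_j=Dg^{N-j}(x_j)^*\omega_N$. We have
\[
\omega^x_j-\omega_j^{x'}=\sum_{l=j}^{N-1}Dg^{l-j}(x_j)^*\big(Dg(x_l)-Dg(x'_l)\big)^*\omega^{x'}_{l+1}.
\]
Apply this first with $x'=z_0$ and then in general. If $\delta$ is small enough we get, with $C_K$ independent of $N$,
\begin{equation}\label{adjoint}
|\omega_0^x-\omega_0|\le\tfrac12,\qquad|\omega^x_j|\le C_Ke^{\eps j},\qquad|\omega^x_j-\omega^{x'}_j|\le C_K|x-x'|e^{-cj/4}.
\end{equation}

Given an adjoint orbit $(\omega_j)_{0\le j\le T}$, where $T\le\infty$, call $k$ a \emph{Pliss time} if $|\omega_j|\le e^{\eps(j-k)}|\omega_k|$ for all $k\le j\le T$.

\begin{lemma}[Pliss]\label{pliss}
If $|\omega_j|\le Ke^{\eps j/2}|\omega_0|$ for $n\le j\le T$, then there are at least $\theta n-\log K$ Pliss times in $[0,n)$.
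\end{lemma}

{\it Proof:} Let $b_k=\max_{k\le j\le T}(\log|\omega_j|-\eps j)$. Then $b_0-b_n\ge\eps n/2-\log K$. The difference $b_k-b_{k+1}$ is at most $R+\eps$, and it vanishes unless $k$ is a Pliss time. $\Box$

\subsection{Quadrilaterals}

A \emph{quadrilateral} of $g\in\mathcal V$ is a closed disk bounded by four arcs that meet transversely at convex corners. Two opposite sides lie in stable manifolds of hyperbolic saddles of $A(g)$. The other two lie in unstable manifolds of saddles of $A(g)$ which have transverse homoclinic points on both stable branches. Quadrilaterals persist under $C^1$-small perturbations.

\begin{lemma}\label{quad}
Let $g\in\mathcal V$.
\begin{enumerate}
\item[(a)] If $\mu$ is a non-periodic ergodic measure on $A(g)$ with $\lambda^+>0$, then almost every point is interior to arbitrarily small quadrilaterals.
\item[(b)] A stable arc contained in $A(g)$ cannot contain both an interior point of a quadrilateral and a point outside it.
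\end{enumerate}
\end{lemma}

{\it Proof:} (a) Consider a Pesin block. No single stable or unstable manifold has positive measure. So the local stable manifold of almost every point $x$ of the block is accumulated from both sides by those of other typical points of the block, and the same holds for its unstable manifold. By Katok's closing lemma \cite{Ka}, typical points of the block are limits of saddles whose local invariant manifolds converge to theirs.

Near $x$ these saddles are all homoclinically related. Choose stable manifolds of such saddles on both sides of $x$, and two unstable manifolds on each side of $x$. The inner ones bound a quadrilateral around $x$. The homoclinic points required by the definition come from the inclination lemma.

(b) Follow such an arc $\sigma$ from the interior point until it first meets the boundary, at a point $y$. Suppose $y$ is on a stable side. Then $\sigma$ is an arc of that stable manifold, so near $y$ it runs along the side or its prolongation. This is impossible, because $\sigma$ arrives from the interior.

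So $y$ lies on an unstable side, contained in some $W^u(p)$, and $\sigma$ is disjoint from that side just before $y$. In linearizing coordinates at $p$ one sees that the backward iterates of $\sigma$ accumulate on a whole stable branch of $p$. Thus $A(g)$ contains this branch as well as $W^u(p)$.

These two curves have a transverse homoclinic point, so they bound infinitely many disjoint disks with boundary in $A(g)$. Each disk contains a point outside $A(g)$. Its preimage under $g^n$, for large $n$, therefore meets $M\setminus S$, and hence contains a component of $M\setminus S$. But there are only finitely many such components. $\Box$

\subsection{Two topological facts}

A path in a rectangle is \emph{crossing} if it joins the left and right sides. Recall that a compact subset of the rectangle meets every crossing path if and only if it contains a continuum joining the top and bottom. It follows that if finitely many disjoint compact sets are each avoided by some crossing path, then so is their union.

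A \emph{cross-cut} of a surface is an embedded arc that meets the boundary exactly at its endpoints. In a simply connected surface a cross-cut has two sides.

\begin{lemma}\label{sides}
Let $\Phi_s$, $s\in[0,1]$, be a continuous family of self-maps of the strip $\R\times[0,1]$. Let $\Gamma_s$ be cross-cuts obtained from $\Gamma_0$ by an ambient isotopy. Suppose that $\Phi_0(\Gamma_0)$ lies strictly on one side of $\Gamma_0$ and that $\Phi_1(\Gamma_1)$ lies strictly on the other side of $\Gamma_1$. Then some $\Phi_s$ has a fixed point.
\end{lemma}

{\it Proof:} Conjugating by the isotopy, we may assume that $\Gamma_s=\Gamma$, and we identify $\Gamma$ with $[0,1]$. Let $u$ be the signed distance to $\Gamma$ and let $\pi$ be a retraction onto $\Gamma$. The map $(s,y)\mapsto\big(u(\Phi_sy),\,y-\pi(\Phi_sy)\big)$ has a zero in $[0,1]^2$, by the Poincar\'e--Miranda theorem. $\Box$

\subsection{Volume growth}

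The \emph{$(n,\delta)$-ball} of a map $F$ at $x$ is the set of points $y$ with $d(F^jx,F^jy)\le\delta$ for $0\le j\le n$. We use Yomdin's theorem in its local form \cite{Yo,Gr}.

\begin{theorem}[Yomdin]\label{yomdin}
Let $F$ be a $C^\infty$ diffeomorphism of a compact manifold $X$, and let $d\ge1$ and $\eta>0$. There are $k\ge1$ and $\delta>0$ with the following property. For every map $\psi:[0,1]^d\to X$ in a $C^k$-bounded family and every $(n,\delta)$-ball $B$, the $d$-dimensional volume of $F^n\circ\psi$ restricted to $\psi^{-1}(B)$, counted with multiplicity, is at most $Ce^{\eta n}$. The constant $C$ does not depend on $\psi$, $B$ or $n$.
\end{theorem}

\section{Some extensions of a theorem of Crovisier and Pujals}

In this section and the next, $A$ is a mildly dissipative attractor of $f$.

\begin{proposition}\label{locate}
Let $\mu$ be an ergodic measure on $A$, and let $O$ be an open set without periodic points such that $\mu(O)>0$. Then the support of $\mu$ is contained in a compact invariant set $Y\subset A$ such that every orbit of $Y$ meets $O$. The set $Y$ has finitely many components, which are cyclically permuted.
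\end{proposition}

{\it Proof:} The measure is not periodic, and $\lambda^+=0$ by \cite{Ka}. Choose a compact set $E\subset O$ of positive measure made of $K$-regular points which satisfy Lemma \ref{equiv}(iii). Choose a point $x$ in the support of $\mu|_E$.

For some $l$, there is an arc of $\Wl(x)\cap O$ through $x$ with both ends outside $f^l(S)$. Push the boundary of $f^l(S)$ slightly inwards to make it transverse to this arc. We get a surface $S'$ with $f(S')\subset\inte S'$ and $A\subset\inte S'$. For $y\in E$ near $x$, the component $\Gamma(y)$ of $\Wl(y)\cap S'$ containing $y$ is a cross-cut of $S'$ close to $\Gamma(x)$. These cross-cuts are disjoint or equal. Moreover $f^n(\Gamma(y))\subset\Gamma(f^ny)$ whenever both are defined.

No stable manifold has positive measure. So we can pick four of these cross-cuts, $\Gamma_0,\dots,\Gamma_3$ from left to right, with two properties:
\begin{itemize}
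\item the set $E_i$ of points $y$ with $\Gamma(y)$ strictly between $\Gamma_{i-1}$ and $\Gamma_i$ has positive measure, for $i=1,2,3$;
\item all the iterates of the four stable manifolds containing them are distinct.
\end{itemize}
Let $Q_i$ be the rectangle between $\Gamma_{i-1}$ and $\Gamma_i$. We may assume that $Q=Q_1\cup Q_2\cup Q_3$ is contained in $O$.

Let $S_0$ be the component of $S'$ containing $Q$, and fix a lift $\tilde Q$ to its universal covering. A \emph{return} is any lift of a map $f^n|_{S_0}$ with $n\ge1$ and $f^n(S_0)\subset S_0$. Write $i\to j$ if some return maps every crossing path of $\tilde Q_i$ to a path that meets both $\tilde\Gamma_{j-1}$ and $\tilde\Gamma_j$. Such an image contains a crossing path of $\tilde Q_j$, so the relation is transitive.

We never have $i\to i$; the argument is the one of \cite{PZ}. Suppose that a return $\Phi$ realizes $i\to i$. Consider the set of points $z\in\tilde Q_i$ such that $\Phi(z)$ lies in $\tilde Q_i$ and has the same horizontal coordinate as $z$. It meets every crossing path, so it contains a continuum from top to bottom. On this continuum the vertical displacement vanishes somewhere. This gives a periodic point in $O$, a contradiction.

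Hence there is an index $i$ from which no arrow starts. For each return $\Phi$ and each $j\in\{1,3\}$, one of the two sets
\[
\tilde Q_i\cap\Phi^{-1}(\tilde\Gamma_{j-1}),\qquad\tilde Q_i\cap\Phi^{-1}(\tilde\Gamma_j)
\]
is avoided by a crossing path. Select one such set for each pair $(\Phi,j)$. By the choice of the $\Gamma_j$, these countably many compact sets are pairwise disjoint. So any finite number of them are avoided by a single crossing path. Let $\tilde\gamma$ be a Hausdorff limit of such paths along an exhaustion, and let $\gamma$ be its projection. Then $\gamma$ is a continuum that meets $\Gamma(y)$ for every $y\in E_i$.

For every return $\Phi$, the set $\Phi(\tilde\gamma)$ lies in a closed side of $\tilde\Gamma_0$ or of $\tilde\Gamma_1$. It also lies in a closed side of $\tilde\Gamma_2$ or of $\tilde\Gamma_3$. Therefore:
\begin{equation}\label{tight}
\text{if $f^n(\gamma)$ has a point strictly between $\Gamma_1$ and $\Gamma_2$, then }f^n(\gamma)\subset Q.
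\end{equation}

By ergodicity there is $T$ such that $\mu\big(\bigcup_{0\le j\le T}f^{-j}E_2\big)>1-\mu(E_i)$. So for every $n\ge1$ there are $y\in E_i$ and $0\le j\le T$ with $f^{n+j}(y)\in E_2$. Since $\gamma$ meets $\Gamma(y)$, property (\ref{tight}) gives $f^{n+j}(\gamma)\subset Q$. Let $Y$ be the set of accumulation points of the sequence $f^n(\gamma)$. Every point of $Y$ enters $Q$ within $T$ iterates. Also $Y$ contains the support of $\mu$, because $\gamma$ meets the stable manifold of a point whose forward orbit is dense in that support.

Finally, choose $y\in E_i$ and $n\ge1$ with $f^n(y)\in E_i$. The continuum $\gamma'=\gamma\cup\Gamma(f^ny)$ meets $f^n(\gamma')$. So its $\omega$-limit set $Y_0$ under $f^n$ is connected. As $\Gamma(f^ny)$ is a stable arc meeting $\gamma$, we have $Y=\bigcup_{0\le j<n}f^j(Y_0)$. $\Box$

\begin{proposition}\label{attractor}
Let $Y\subset A$ be a nonempty compact invariant set with finitely many components and no periodic points.
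\begin{enumerate}
\item[(a)] Every ergodic measure on $Y$ has $\lambda^+=0$, and for every $\eta>0$ there is $n_0$ with $\|Df^{n_0}\|<e^{\eta n_0}$ on $Y$.
\item[(b)] $Y$ is an attractor.
\item[(c)] The basin of $Y$ has finitely many components. Each is an open annulus, on whose homology the first return of $f$ acts trivially.
\end{enumerate}
\end{proposition}

{\it Proof:} (a) No component of $Y$ is a point, since it would be periodic. If some ergodic measure on $Y$ had $\lambda^+>0$, then $Y$ would meet the boundary of a small quadrilateral, by Lemma \ref{quad}(a). It would then contain a saddle. So $\lambda^+=0$, and the uniform bound follows from the subadditive variational principle \cite{Sc}. Note that it gives $\|Df^n\|\le Ce^{\eta n}$ along all orbit segments that stay close enough to $Y$.

(b) Suppose that $Y$ is not an attractor. Then for every $d_0>0$, the compact set of points whose backward orbits stay within distance $d_0$ of $Y$ is strictly larger than $Y$. Let $y$ be a point of this set at maximal distance $d>0$ from $Y$. Its backward orbit stays within distance $d$ of $Y$. We will let $d\to0$. Put
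\[
\eta=\min\{\eps,c\theta/20\},\qquad T=\lfloor|\log d|/(4\eta)\rfloor,\qquad y_j=f^{j-T}(y).
\]

Let $\bar y$ be a point of $Y$ closest to $y_0$. By (a), the first $T$ iterates of the segment from $y_0$ to $\bar y$ stay close to $Y$, and $\|D^2f^T\|\le CTe^{3\eta T}$ on this segment. Hence
\[
d\le|y_T-f^T(\bar y)|\le d\,\|Df^T(y_0)\|+CTe^{3\eta T}d^2.
\]
So $\|Df^T(y_0)\|\ge1/2$ for small $d$, and there is an adjoint orbit with $|\omega_T|\le2|\omega_0|$. By Lemma \ref{pliss} it has at least $\theta T/3$ Pliss times $k\le T-\theta T/2$.

Continue the orbit after time $T$ by affine maps that fix $\omega_T$ and contract $\omega_T^\perp$ by $e^{-c}$. At each Pliss time $k$ the point $y_k$ is then $K$-regular, with $K$ independent of $d$; the lower bound comes from (a). Let $W_k$ be the arc given by Lemma \ref{stable}. If $W_k$ meets $Y$ for one of the above times $k$, then
\[
e^{-4\eta(T+1)}\le d\le Ce^{-c(T-k)/2}\le Ce^{-c\theta T/4},
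\]
which is false for small $d$. So these arcs miss $Y$.

Along a sequence $d\to0$, the empirical measures of $y_0,\dots,y_T$ converge to an invariant measure $\nu$ on $Y$. The set $P$ of accumulation points of the above points $y_k$ has $\nu(P)\ge\theta/3$. Every $x\in P$ is $K$-regular, and $\Wl(x)$ is a $C^1$ limit of arcs that miss $Y$.

By Lemma \ref{equiv}(iii), for almost every $x\in P$ both halves of $\Wl(x)$ contain points outside $Y$. As $\nu$ gives no mass to stable manifolds, we can choose such an $x$ which is a limit of points $x_i\in P$ lying in distinct stable manifolds. Take a thin rectangle around an arc of $\Wl(x)$ through $x$, whose two short sides miss $Y$. For large $i$, the arcs $\Wl(x_i)$ run through it from one short side to the other. They are disjoint, and we may assume that they are monotonically ordered. Next to each of them runs an arc that misses $Y$. These arcs separate the points $x_{2i}$ from each other in $Y$. So $Y$ has infinitely many components, a contradiction.

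(c) Let $U$ be a compact surface with $f(U)\subset\inte U$ and $\bigcap f^n(U)=Y$. The map $f$ permutes the components of the basin, and each is eventually sent to one of the finitely many that meet $U$. So there are finitely many components.

Let $h$ be the first return of $f$ to a component $\mathcal B_0$. Then $H_*(\mathcal B_0;\mathbb Q)$ is the direct limit of $H_*(U\cap\mathcal B_0;\mathbb Q)$ under $h_*$. It is finite-dimensional, and the traces of $h_*^k$ on the two spaces agree. There are no periodic points, so the Lefschetz formula gives $\operatorname{tr}(h_*^k|H_1(\mathcal B_0))=1$ for all $k\ge1$. Since $h_*$ is invertible, $H_1(\mathcal B_0)$ has rank one and $h_*$ is the identity on it. An open orientable connected surface with first Betti number one is an annulus. $\Box$

\section{Main technical result}

\begin{theorem}\label{main}
Let $A$ be a mildly dissipative attractor of $f\in\diff^r(M)$, $2\le r\le\infty$. Let $Y\subset A$ be a nonempty compact invariant set without periodic points, with finitely many components that are cyclically permuted. Then there are diffeomorphisms arbitrarily $C^r$-close to $f$ having a periodic orbit in an arbitrarily small neighborhood of $Y$.
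\end{theorem}

{\it Proof:} By Proposition \ref{attractor}, $Y$ is an attractor and its basin $\mathcal B$ is a cycle of open annuli. Let $U\subset\mathcal B\cap\inte S$ be a small compact surface with $Y\subset U$ and $f(U)\subset\inte U$. Suppose, for a contradiction, that no $g$ in some $C^r$-neighborhood $\mathcal U\subset\mathcal V$ of $f$ has a periodic point in $U$.

Let $\tilde{\mathcal B}$ be the union of the universal coverings of the annuli, and let $\tilde U$ be the preimage of $U$. By Proposition \ref{attractor}(c), there are a lift $\tilde f$ and a deck transformation $\mathsf T$ which commute, with $\mathsf T$ generating the deck group of each component. For $g$ near $f$, let $\tilde g$ be the lift of $g|_U$ near $\tilde f$. It also commutes with $\mathsf T$.

\medskip
{\bf Optimal chains.} A \emph{chain of type $(p,q)$} for $g$ is a sequence $(z_j)_{j\in\mathbb Z}$ in $\tilde U$ such that $z_{j+q}=\mathsf T^pz_j$ and the \emph{jumps} $e_j=z_{j+1}-\tilde g(z_j)$ are small. Its \emph{cost} is $\sum_{j=0}^{q-1}|e_j|^2$. Shifting the indices, or applying $\mathsf T$, changes neither the type nor the cost.

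For a given type, let $E(g)$ be the least cost. Where it is small, it is attained by compactness and depends continuously on $g$. It is positive for $g\in\mathcal U$. A chain realizing it is called \emph{optimal}. Since $Y$ contains a recurrent point, there are types for which $E(f)$ is arbitrarily small. If $g\to f$ and the cost tends to $0$, then $q\to\infty$ and the projection of the chain approaches $Y$.

An optimal chain of small cost lies in the interior of $\tilde U$. Differentiating the cost with respect to $z_j$ gives $e_{j-1}=Dg(z_j)^*e_j$. So
\[
\omega_j:=e_{j-1}
\]
is a $q$-periodic adjoint orbit for the sequence of maps $G_j=\tilde g+e_j$, along the orbit $(z_j)$.

By Proposition \ref{attractor}(a), we may shrink $U$ and $\mathcal U$ and find $K$ such that any product of $n$ consecutive derivatives, along a chain of small cost, has norm at most $Ke^{\eps n}$. We also require $K\ge10/(1-e^{-\eps/2})$. Call a time $k$ \emph{good} if
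\[
|\omega_{k+j}|\le Ke^{\eps j/2}|\omega_k|\qquad\text{for all }j\ge0.
\]
At a good time, $z_k$ is $K$-regular for the sequence $(G_j)_{j\ge k}$.

Put $W=\sum_{j=0}^{q-1}|\omega_j|$. If $k$ is not good, then $|\omega_k|<K^{-1}e^{-\eps j/2}|\omega_{k+j}|$ for some $j$. Summing over one period gives
\begin{equation}\label{weights}
\sum_{k\text{ not good}}|\omega_k|\le K^{-1}\sum_{j\ge0}e^{-\eps j/2}\,W\le W/10.
\end{equation}

Limits of good points need not be typical for any measure. The next lemma shows that their stable manifolds are nevertheless long.

\begin{lemma}\label{exit}
Suppose that $x\in Y$ has an adjoint orbit with $|\omega_j|\le Ke^{\eps j/2}|\omega_0|$ for all $j\ge0$. Then no branch of $W^s(x)$ is contained in $S$.
\end{lemma}

{\it Proof:} By Lemma \ref{pliss}, the Pliss times $k$ have lower density at least $\theta$. At each of them $f^k(x)$ is $K$-regular. If a branch of $W^s(x)$ lies in $S$, then one half of $\Wl(f^kx)$ lies in $f^k(S)$. So every accumulation point of these points $f^k(x)$ has half of its local stable manifold in $A$. These accumulation points have mass at least $\theta$ for any limit of the empirical measures of $x$. This contradicts Lemma \ref{equiv}(iii). $\Box$

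\begin{lemma}\label{coherent}
There are $\delta_0>0$ and a neighborhood $\mathcal U_0\subset\mathcal U$ of $f$ with the following property. Let $(z_j)$ and $(z'_j)$ be optimal chains of the same type for $g,g'\in\mathcal U_0$, with costs less than $\delta_0$. Let $k$ and $k'$ be good times for them. If the projections of $z_k$ and $z'_{k'}$ are $\delta_0$-close, then
\[
\Big|\frac{\omega_k}{|\omega_k|}-\frac{\omega'_{k'}}{|\omega'_{k'}|}\Big|<\frac12 .
\]
\end{lemma}

{\it Proof:} Otherwise there is a sequence of counterexamples in which $g,g'\to f$ and the costs tend to $0$. Shifting indices and applying powers of $\mathsf T$, we may assume that $k=k'=0$ and that $z_0$ and $z_0'$ converge to the same lift of a point $x\in Y$. We may also assume that the two unit vectors converge to distinct limits $\omega$ and $\omega'$. Each of these starts an adjoint orbit as in Lemma \ref{exit}. Both are normal to $W^s(x)$, so $\omega'=-\omega$.

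Let $\mathcal B_0$ be the component of $\mathcal B$ containing $x$. Choose a closed essential annulus $N\subset\mathcal B_0\cap U$ whose interior contains $Y\cap\mathcal B_0$; a high iterate of a large closed annulus of $\mathcal B_0$ will do. By Lemma \ref{exit}, both branches of $W^s(x)$ leave $N$. After moving $\partial N$ slightly, the arc of $W^s(x)$ between the two first exits is a cross-cut $\Gamma_*$ transverse to $\partial N$.

We work in the strip $\tilde N$. Far along the sequence, the stable manifolds of $z_0$ and $z'_0$, for their respective sequences of maps, contain cross-cuts $\Gamma$ and $\Gamma'$. These are uniformly contracted and $C^1$-close to the lift of $\Gamma_*$.

Consider $\Phi=\mathsf T^{-p}\circ G_{q-1}\circ\dots\circ G_0$, which fixes $z_0$. Since $q\to\infty$, Lemma \ref{stable}(b) shows that $\Phi(\Gamma)$ is a tiny subarc of $\Gamma$ around $z_0$. Now replace the last jump $e_{q-1}=\omega_0$ by half of it, and call the resulting map $\Phi_0$. Then $\Phi_0(\Gamma)=\Phi(\Gamma)-\omega_0/2$. This set lies strictly on the side of $\Gamma$ opposite to $\omega$. The same construction for the second chain gives a map $\Phi_1$ such that $\Phi_1(\Gamma')$ lies strictly on the side of $\Gamma'$ opposite to $\omega'=-\omega$.

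Join $\Phi_0$ to $\Phi_1$ in three stages:
\begin{enumerate}
\item scale all the jumps of $\Phi_0$ down to zero, which leads to $\mathsf T^{-p}\tilde g^q$;
\item move $g$ to $g'$ along a path close to $f$;
\item scale the jumps up from zero to those of $\Phi_1$.
\end{enumerate}
All these maps send $\tilde N$ into itself, because $q$ is large and $Y$ is an attractor. None of them has a fixed point. Indeed, in the first or third stage a fixed point would give a chain of type $(p,q)$ that is cheaper than an optimal one. In the second stage it would give a periodic point in $U$. Since $\Gamma$ and $\Gamma'$ are isotopic near $\Gamma_*$, this contradicts Lemma \ref{sides}. $\Box$

\medskip
{\bf The perturbation.} Fix smooth functions $\chi_i\ge0$, finite in number, with $\sum\chi_i\le1$ on $M$ and $\sum\chi_i=1$ near $U$. We take their supports in $S$ and of diameter less than $\delta_0$.

Fix a type. For each $i$, consider all the optimal chains of this type for maps in $\mathcal U_0$, with cost less than $\delta_0$. If one of them projects into the support of $\chi_i$ at a good time $k$, pick one such chain and time, and put $u_i=\omega_k/|\omega_k|$. Otherwise put $u_i=0$. Define
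\[
X=\sum_i\chi_iu_i,\qquad g_t=\phi_t\circ f,
\]
where $\phi_t$ is the flow of $X$. Whatever the type, $X$ belongs to a fixed compact family of smooth vector fields, and $|X|\le1$. So there is $\tau>0$, independent of the type, such that $g_t\in\mathcal U_0$ for $0\le t\le\tau$.

Suppose that $E=E(g_t)<\delta_0$ and take an optimal chain for $g_t$. By Lemma \ref{coherent}, $\langle X(z_k),\omega_k\rangle\ge|\omega_k|/2$ at every good time. With (\ref{weights}) this gives
\[
\sum_{k=0}^{q-1}\langle X(z_k),\omega_k\rangle\ge\tfrac12\cdot\tfrac9{10}W-\tfrac1{10}W\ge0.35\sqrt E .
\]
Keep the points $z_j$ fixed and increase $t$. The derivative of their cost is
\[
-2\sum_j\langle e_j,X(z_{j+1}-e_j)\rangle\le-0.7\sqrt E+2\|DX\|E\le-\tfrac12\sqrt E,
\]
as soon as $E$ is below a threshold that does not depend on the type. So the upper right derivative of $t\mapsto\sqrt{E(g_t)}$ is at most $-1/4$.

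Choose the type so that $E(f)$ is below both this threshold and $\delta_0$, and $4\sqrt{E(f)}<\tau$. Then $E(g_t)$ vanishes for some $t<\tau$. This is a contradiction. $\Box$

\medskip
{\bf Remark:} Proposition \ref{attractor}(c) is essential in Lemma \ref{coherent}. Because the deck group is cyclic and commutes with the dynamics, the same map $\mathsf T^{-p}\tilde g^q$ appears at every time of the chain.

\section{On stable arcs of $C^r$-generic diffeomorphisms}

We no longer assume mild dissipation. Put $\beta=c/(40R)$. A point $y\in A(g)$ is \emph{$K$-sparse} if, for every $n\ge K$, at most $\beta n$ of the points $y,g^{-1}y,\dots,g^{-n+1}y$ are interior to a quadrilateral of diameter less than $1/K$. Since quadrilaterals persist, this is a closed condition on $(g,y)$.

\begin{lemma}\label{entropy}
Let $(g_t)$ be a continuous family in $\mathcal V$ with compact parameter set, and let $F(t,y)=(t,g_t^{-1}y)$. For every $\delta>0$, the set of pairs $(t,y)$ such that $y$ is $K$-sparse for $g_t$ can be covered by $Ce^{cn/20}$ $(n,\delta)$-balls of $F$.
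\end{lemma}

{\it Proof:} Take maximal $(n,\delta)$-separated subsets of this set. By the standard proof of the variational principle \cite[Theorem 8.6]{Wa}, their exponential growth rate is at most the entropy of some limit $\nu$ of their averaged empirical measures.

Let $H$ be the open set of pairs $(t,y)$ with $y$ interior to a quadrilateral of $g_t$ of diameter less than $1/K$. Then $\nu(H)\le\beta$. Each ergodic component of $\nu$ is carried by one of the sets $\{t\}\times A(g_t)$. If it has positive entropy, then by Ruelle's inequality it has $\lambda^+>0$ and entropy at most $R$. By Lemma \ref{quad}(a) it gives full mass to $H$. So $h(\nu)\le\beta R=c/40$. $\Box$

\begin{theorem}\label{nowhere}
Fix $K$ and $2\le r\le\infty$.
\begin{enumerate}
\item[(I)] The set of $g\in\mathcal V$ having a $K$-regular point $z\in A(g)$ such that one half of $\Wl(z)$ consists of $K$-sparse points is closed and nowhere dense in the $C^r$ topology.
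\item[(II)] Let $p_g\in A(g)$ be the continuation of a hyperbolic saddle over an open subset of $\mathcal V$. The set of $g$ for which one half of the local stable manifold of $p_g$ consists of $K$-sparse points is closed and nowhere dense in that open subset.
\end{enumerate}
\end{theorem}

{\it Proof:} Both sets are closed by continuity of the local stable manifolds. Suppose that one of them has interior. Then it contains an open subset $\mathcal W$ of $\diff^\infty(M)$. We will move $m$ points of the arc independently, by means of $m$ parameters, and obtain more volume growth than Theorem \ref{yomdin} allows. We take
\[
m=\lceil6R/c\rceil .
\]

\medskip
{\bf Choice of a box.} Let $g\in\mathcal W$ and let $\sigma$ be the corresponding smooth arc. By Lemma \ref{entropy} and Theorem \ref{yomdin}, the length of $g^{-n}(\sigma)$ is at most $Ce^{cn/10}$. By Chebyshev's inequality and the Borel--Cantelli lemma, the unit tangent vector $v$ at almost every point of $\sigma$ satisfies $\sup_ne^{-cn/2}|Dg^{-n}v|<\infty$. Choose an integer $K'$ and a non-periodic density point of the set where this supremum is at most $K'/2$.

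Let $k_0$ be a large integer, depending only on $K$, $K'$ and $\mathcal V$, to be specified below. Near the density point choose flat coordinates $(s,y)$ and a small box $B=[0,\ell]\times[-\ell,\ell]$, from a fixed countable family. Let $\hat B$ be the open concentric box of twice the size. Let $I_i=[(2i-1)\ell/2m,\,i\ell/m]$ for $1\le i\le m$. We can arrange the following:
\begin{enumerate}
\item[(B1)] $g^j(\hat B)\cap\hat B=\emptyset$ for $1\le j\le k_0$.
\item[(B2)] The arc contains a graph $y=\sigma(s)$ over $[0,\ell]$, with $|\sigma|\le\ell/2$ and $|\sigma'|\le1/2$.
\item[(B3)] At least half of each $I_i$, in measure, consists of values $s$ such that
\begin{equation}\label{past}
|Dg^{-n}(s,\sigma(s))\cdot(1,\sigma'(s))|\le K'e^{cn/2}\qquad\text{for all }n\ge0.
\end{equation}
\end{enumerate}
In case (II) we choose the density point in the outermost fundamental domain. We also require that the local stable manifold of the orbit of $p_g$ meets $B$ only along this graph, and that its image under $g$ misses the closure of $\hat B$.

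For fixed $K'$ and $B$, these conditions define an $F_\sigma$ set of diffeomorphisms. By Baire's theorem, one of these countably many sets contains a $C^\infty$-neighborhood of some map $g$. We fix $K'$, $B$ and $g$.

Choose smooth vector fields $X_1,\dots,X_m$ with disjoint supports in $\hat B$ such that
\[
X_i=(0,1)\text{ on }I_i\times[-\ell,\ell],\qquad|X_i|\le1,\qquad\|DX_i\|\le Cm/\ell .
\]
Let $\psi_t$ be the time-one map of $\sum t_iX_i$, and put $g_t=\psi_t^{-1}\circ g$. Here $t$ ranges over a cube $P\subset\R^m$ around $0$, so small that every $g_t$ satisfies the conditions above. With $x_j=g_t^j(x)$, we have
\begin{align}
\partial_{t_i}g_t^N(x)&=-\sum_{j=1}^NDg_t^{N-j}(x_j)X_i(x_j),\label{forward}\\
\partial_{t_i}g_t^{-n}(x)&=Dg_t^{-n}(x)\sum_{j=0}^{n-1}Dg_t^j(x_{-j})X_i(x_{-j}).\label{backward}
\end{align}

Let $\Sigma$ be the set of $(t,s_1,\dots,s_m)\in P\times I_1\times\dots\times I_m$ such that some graph $\sigma$ as in (B2), for $g_t$, satisfies (\ref{past}) at all the $s_l$. By (B3), $\Sigma$ has positive outer measure. We will show that it has measure zero.

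\medskip
{\bf Smooth approximations of the graphs.} The graph $\sigma$ may depend wildly on $t$. We claim that for large $n$ there is a collection of at most $Ce^{(4R+mc/10)n}$ smooth maps
\[
(t,s_1,\dots,s_m)\mapsto\big(\zeta_1(t,s_1),\dots,\zeta_m(t,s_m)\big),
\]
each defined on a box, with the following properties:
\begin{enumerate}
\item[(Z1)] after an affine reparametrization by the unit cube, they are bounded in every $C^k$ norm, independently of $n$;
\item[(Z2)] $|\partial_{t_i}\zeta_l|\le1/(8m^2)$ for all $i$ and $l$;
\item[(Z3)] for every point of $\Sigma$, with graph $\sigma$, one of these maps satisfies, for all $l$,
\[
|\zeta_l(t,s_l)-\sigma(s_l)|+|\partial_s\zeta_l(t,s_l)-\sigma'(s_l)|\le Ce^{-3Rn}.
\]
\end{enumerate}
In case (II), the maps $g_t$ coincide with $g$ near the local stable manifold. So the graph does not depend on $t$, and one map suffices.

In case (I), put
\[
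N=\lceil12Rn/c\rceil,\qquad\Lambda=e^{5\eps N},\qquad\rho=\Lambda^{-5}.
\]
A point of $\Sigma$, together with its graph, defines a \emph{configuration}
\[
\big(t,\ \sigma(0),\ s_1,\sigma(s_1),\ \dots,\ s_m,\sigma(s_m)\big)\in\R^{3m+1}.
\]
Cover the configurations by $C\rho^{-3m-1}\le Ce^{mcn/10}$ cubes of side $\rho$, and choose a reference configuration in each cube. Its graph lies in the local stable manifold of a $K$-regular point. Let $(\omega_j)$ be the adjoint orbit of that point, with $|\omega_0|=1$, and define
\[
\xi(t,x)=\langle\omega_N,\iota(g_t^Nx)\rangle .
\]

Along the orbits of the reference graph, (\ref{window}) shows that all the iterates up to time $N$ of $(t,x)\mapsto(t,g_tx)$ have derivative at most $CNe^{4\eps N}$, from any starting time. This bound persists, up to a factor $2$, for initial points within distance $\Lambda^{-2}$. The chain rule and induction on $k$ then give, in that neighborhood,
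\begin{equation}\label{crude}
\|D^k\xi\|\le C_k\Lambda^{2k}.
\end{equation}
In particular, the first derivatives of $\xi$ vary by $O(1/\Lambda)$ over distances $O(\rho)$.

For any graph $\sigma$ of any $g_t$, Lemma \ref{stable}(a) shows that the derivative of $\xi(t,\cdot)$ along $\sigma$ is $O(\Lambda e^{-cN/2})$. On the reference graph, the gradient of $\xi$ in $x$ is the vector $\omega_0^x$ of (\ref{adjoint}), whose norm is between $1/2$ and $3/2$. Hence $|\partial_y\xi|\ge1/4$ within distance $O(\rho)$ of that graph.

By (\ref{forward}) and (B1),
\[
\partial_{t_i}\xi(t,x)=-\sum_{k_0<j\le N}\langle\omega_j^x,X_i(x_j)\rangle .
\]
For two points $x,x'$ of the reference graph we have $|x_j-x_j'|\le C_K\ell e^{-cj/2}$. So (\ref{adjoint}) and the bound on $DX_i$ give
\begin{equation}\label{cancel}
|\partial_{t_i}\xi(t,x)-\partial_{t_i}\xi(t,x')|\le C_Km\,e^{-ck_0/4}.
\end{equation}
The constant here does not depend on $\ell$.

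Let $y_0$ range over a net of spacing $e^{-cN/3}$ in the side of the cube that corresponds to $\sigma(0)$. Define $\zeta_l(t,s)$, near the reference configuration, by
\[
\xi\big(t,s,\zeta_l(t,s)\big)=\xi(t,0,y_0).
\]
By the estimates above, the implicit function theorem applies on the whole cube, and $\zeta_l$ stays within $O(\rho)$ of the reference value.

Property (Z2) follows from (\ref{cancel}) if $k_0$ is large. Rescale all the variables, and the equation, by $\rho$. The rescaled equation has bounded first derivatives, and its derivatives of order $k\ge2$ are at most $C_k\rho^{k-1}\Lambda^{2k}\le C_k$. This gives (Z1).

For (Z3), take any configuration in the cube and choose $y_0$ closest to $\sigma(0)$. Since $\xi$ is almost constant along $\sigma$, we get $|\zeta_l-\sigma(s_l)|\le Ce^{-cN/3}$. By (\ref{crude}), the slopes then differ by at most $C\Lambda^4e^{-cN/3}\le Ce^{-3Rn}$. Finally, the net has at most $Ce^{4Rn}$ points. This proves the claim.

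\medskip
{\bf Volume growth.} Take a point of $\Sigma$ and a map $\zeta$ given by (Z3). Put
\[
x^l=(s_l,\zeta_l(t,s_l)),\qquad v^l=(1,\partial_s\zeta_l(t,s_l)).
\]
We have $\|Dg_t^{-j}\|+\|D^2g_t^{-j}\|\le Ce^{2Rj}$. So, up to time $n$, the backward orbit of $(x^l,v^l)$ stays $Ce^{-Rn}$-close to that of the corresponding point and tangent vector of $\sigma$. In particular it stays in $S$, and $|Dg_t^{-j}v^l|\le2K'e^{cj/2}$ for $j\le n$.

We compute the Jacobian $J$ of the map
\[
(t,s_1,\dots,s_m)\mapsto\big(g_t^{-n}x^1,\dots,g_t^{-n}x^m\big)\in M^m .
\]
Pull its derivative back to time $0$ in each factor. The derivative with respect to $s_l$ becomes $v^l$. So, by (\ref{backward}),
\[
|J|=|\det(a_{li})|\prod_l|\det Dg_t^{-n}(x^l)|,
\]
where
\[
a_{li}=\partial_{t_i}\zeta_l+\sum_{j=0}^{n-1}v^l\wedge Dg_t^j(x^l_{-j})X_i(x^l_{-j}).
\]
The term $j=0$ equals $1$ if $i=l$, and $0$ otherwise. The terms with $1\le j\le k_0$ vanish by (B1). Each remaining term is at most
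\[
|\det Dg_t^j(x^l_{-j})|\cdot|Dg_t^{-j}v^l|\le2K'e^{-cj/2}.
\]
For $k_0$ large, (Z2) now shows that the entries of $(a_{li})$ are within $1/(4m^2)$ of those of the identity matrix. This is our last condition on $k_0$. We conclude that
\[
|J|\ge\tfrac12e^{mcn}.
\]

Extend the family $(g_t)$ to a torus of parameters, and apply Theorem \ref{yomdin} with $d=2m$ and $\eta=c/20$ to
\[
(t,x^1,\dots,x^m)\mapsto(t,g_t^{-1}x^1,\dots,g_t^{-1}x^m).
\]
The points of the graphs are $K$-sparse. By Lemma \ref{entropy}, applied with a smaller radius, all the tuples $(t,x^1,\dots,x^m)$ considered above lie in at most $Ce^{mcn/20}$ $(n,\delta)$-balls. For one map $\zeta$ and one ball, Theorem \ref{yomdin}, property (Z1) and the bound on $J$ show that the corresponding part of $\Sigma$ has measure at most $Ce^{cn/20}e^{-mcn}$.

Summing over all the maps $\zeta$ and all the balls, the outer measure of $\Sigma$ is at most
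\[
C\exp\Big[\Big(4R+\frac{mc}{10}+\frac{mc}{20}+\frac c{20}-mc\Big)n\Big]\le Ce^{-4Rn/5}.
\]
Letting $n\to\infty$, we find that $\Sigma$ has measure zero. This contradiction completes the proof. $\Box$

\section{Proofs of the main results}

\subsection{Proof of Theorem D}

Suppose that the support of $\mu$ is not contained in the closure of the periodic points. Then some open set $O$ without periodic points has positive measure. The set $Y$ given by Proposition \ref{locate} has no periodic points, because all its orbits meet $O$. Proposition \ref{attractor} gives the conclusion. $\Box$

\subsection{Proof of Theorem B}

Let $O$ be a small ball around $x$. We claim that there are diffeomorphisms arbitrarily close to $f$ with a periodic point in $O$. We may assume that $f$ has none there. Some ergodic measure on $A$ gives mass to $O$, so Proposition \ref{locate} gives a set $Y$ all of whose orbits meet $O$. By compactness, if $g$ is close to $f$, then every orbit of $g$ that stays close to $Y$ also meets $O$. The claim now follows from Theorem \ref{main}.

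To move the periodic point to $x$, conjugate by a translation multiplied by a fixed cut-off function. This conjugacy tends to the identity in the $C^\infty$ topology as $O$ shrinks to $x$. $\Box$

\subsection{Proof of Theorem C}

All dissipative attractors of all diffeomorphisms arise from a countable family of surfaces $S$, area forms and neighborhoods $\mathcal V$. In each $\mathcal V$, countably many continuations account for all hyperbolic saddles. So a generic $f$ avoids all the sets in Theorem \ref{nowhere}, for all integers $K$.

Let $\mu$ be an ergodic measure on a dissipative attractor $A$ of such an $f$, and assume that $\mu$ is not a sink. Suppose that Lemma \ref{equiv}(ii) fails. By ergodicity, almost every point has a stable branch in $A$. There are three cases.

\begin{itemize}
\item {\it $\mu$ is not periodic and $\lambda^+>0$.} This contradicts Lemma \ref{quad}: a typical point is interior to a quadrilateral so small that its branch leaves it.

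\item {\it $\mu$ is a hyperbolic saddle.} The finitely many iterates of the branch lie in $A$, and they have diameter greater than $1/K$ for large $K$. By Lemma \ref{quad}(b), every point of the branch is $K$-sparse. This is excluded by (II).

\item {\it $\lambda^+=0$.} Choose $K_0$ such that the $K_0$-regular points have measure greater than $1-\beta$. Let $x$ be a typical such point, and let $h\subset A$ be a branch of $W^s(x)$. Whenever $f^{-j}(x)$ is $K_0$-regular, the branch $f^{-j}(h)$ has diameter at least $\delta_{K_0}$. By Lemma \ref{quad}(b), it then misses the interior of every quadrilateral of smaller diameter. By Birkhoff's theorem, for large $K$ all the points of $h\cup\{x\}$ are $K$-sparse, and $x$ is $K$-regular. This is excluded by (I).
\end{itemize}
So Lemma \ref{equiv}(ii) holds, and $A$ is mildly dissipative. $\Box$

\subsection{Proof of Theorem A and of its corollary}

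For each $O$ in a countable basis of $M$, let $\mathcal H_O$ be the open set of diffeomorphisms having a hyperbolic periodic point in $O$. A generic $f$ satisfies the conclusion of Theorem C and lies on the boundary of no $\mathcal H_O$.

Suppose that $O$ meets the support of an invariant measure on a dissipative attractor of $f$. By Theorem B, $f$ is a limit of diffeomorphisms with a periodic point in $O$. A further small perturbation makes that point hyperbolic. So $f$ belongs to the closure of $\mathcal H_O$, and hence to $\mathcal H_O$. This proves Theorem A.

For the corollary, note that every attractor carries an invariant measure and contains all the periodic points in its basin. So every dissipative attractor of $f$ contains a periodic point, by Theorem A. If a periodic continuum inside such an attractor had no periodic point, then its orbit would itself be a dissipative attractor, by Proposition \ref{attractor}. It would therefore contain a periodic point, which is a contradiction. $\Box$

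\end{document}
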